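# Split tangent bundles in Fujiki's class, with or without integrability

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X$ be a compact complex manifold whose tangent bundle is a direct sum $T_X=\bigoplus E_i$ of holomorphic sub-bundles. We call the splitting *integrable* if every partial sum is closed under the Lie bracket. Beauville [B] conjectured that, when $X$ is Kähler, an integrable splitting comes from a product decomposition of the universal covering $\widetilde X$. He proved this for Kähler–Einstein manifolds, for sums of line bundles of negative degree, and for surfaces. Further cases were treated in [Dr], [B-P-T], [H1], [D-P-P-T] and [H3]. The conjecture was recently proved in [O1] for two summands, which is the essential case.

Two hypotheses remain: the Kähler condition and integrability. In this note we weaken the first and determine what survives without the second. We work in Fujiki's class $\mathcal C$ of compact manifolds bimeromorphic to Kähler manifolds. It contains all Moishezon manifolds, hence all smooth complete algebraic varieties. For $X$ in this class we prove the following.

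*a*) The conjecture holds: every integrable splitting comes from a product decomposition of $\widetilde X$ (Theorem A).

*b*) With no integrability assumption, the conjecture holds for the base of the rational quotient, taken on a canonical dense Zariski open subset of $X$. Over this base the splitting has an explicit description (Theorem C).

*c*) If $T_X=E\oplus F$ and only $E$ is integrable, then $\widetilde X$ is a holomorphic fibre bundle whose fibres are the leaves of $E$ (Theorem D).

Statements *b*) and *c*) appear to be new even for projective manifolds. Statement *c*) was known for $E$ of rank one on a Kähler manifold [B-P-T], and for rationally connected projective manifolds [H1]. The general fibre of the rational quotient was studied in [H2] and [O2]. The examples of §2 show that class $\mathcal C$ cannot be enlarged to that of balanced manifolds, and that in *b*) and *c*) one cannot ask for a compatible product decomposition of $\widetilde X$.

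All three results come from one existence theorem, valid for an arbitrary splitting $E\oplus F$: a disc tangent to $E$ and a disc tangent to $F$ with the same centre span a bidisc (Theorem B). Such bidiscs are the "boxes" of [O1] and [O2]. Those papers prove their Hartogs property, for integrable splittings of Kähler manifolds and for rational maps to projective manifolds respectively. The area bound of [O1] rests on the remark that the derivative of a box in one mixed direction controls all its derivatives. We use this remark too, but in class $\mathcal C$ there is only a Kähler *current*, with respect to which the projectors of the splitting are not a priori bounded. The new ingredients are an energy estimate which tolerates the poles of the current (4.1), and a contact argument showing that this weak estimate suffices (4.4–4.6). No result of [O1] or [O2] is assumed.

## 1. Integrable splittings

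**Theorem A.** *Let $X$ be a compact complex manifold of class $\mathcal C$, with an integrable splitting $T_X=\bigoplus_{i\in I}E_i$. Then $\widetilde X$ is a product $\prod_{i\in I}U_i$ of complex manifolds, each $E_i$ lifts to $T_{U_i}$, and $\pi_1(X)$ acts diagonally.*

**(1.1)** Manifolds are connected and paths are piecewise real-analytic. Let $M$ be a complex manifold, possibly non-compact, with $T_M=E\oplus F$. An *$E$-path* is a path tangent to $E$. A *rectangle* is a continuous map $h:[0,1]^2\to M$, real-analytic on each closed cell of a grid, such that every $h(\cdot,t)$ is an $E$-path and every $h(s,\cdot)$ is an $F$-path. The splitting is *complete* if any $E$-path and any $F$-path with the same origin are the sides $h(\cdot,0)$ and $h(0,\cdot)$ of a rectangle.

We show in §§3–4, independently of this section, that every splitting on a manifold of class $\mathcal C$ is complete. Theorem A then follows from Proposition 1.3. The arguments of this section are classical ([K], [B-H]); we recall them because we need them on open manifolds as well.

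**Lemma 1.2.** *Suppose that $E\oplus F$ is complete and $E$ is integrable. Let $L_x$ be the universal covering of the leaf of $E$ through $x$. Then an $F$-path from $x$ to $y$ induces a biholomorphism $L_x\to L_y$.*

*Proof.* In a chart $(x',x'')$ where the plaques of $E$ are $x''=\mathrm{const}$, the bundle $F$ has equations $dx'=A(x',x'')\,dx''$. So an $F$-path $\gamma$ deforms uniquely to $F$-paths with the same local projections $x''$, starting at nearby points of the initial plaque. Their endpoints define a germ of biholomorphism $t_\gamma$ between the plaques at the two ends of $\gamma$.

In a rectangle, the paths $h(s,\cdot)$ are deformations of one another in this sense. Hence the germs $t_{h(s,\cdot)}$ form an analytic continuation along $h(\cdot,0)$. By completeness $t_\gamma$ continues along every path in the leaf, so it defines a holomorphic map $L_x\to L_y$. The reverse path gives the inverse. ∎

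**Proposition 1.3.** *Let $T_M=\bigoplus E_i$ be an integrable splitting such that each splitting $E_i\oplus(\bigoplus_{j\ne i}E_j)$ is complete. Then the conclusion of Theorem A holds for $M$.*

*Proof.* Take first two summands $E,F$. By the Frobenius theorem $M$ is covered by product charts. Let $U,V$ be the universal coverings of the two leaves through a point $x$. A product chart at $x$ gives a germ of map $\Phi:U\times V\to M$.

A path in $U\times V$ is a pair consisting of an $E$-path and an $F$-path, and these span a rectangle $h$. Combine the two germs of Lemma 1.2 which end at $h(s,t)$ in a product chart at that point. This gives an analytic continuation of $\Phi$ over $[0,1]^2$, and in particular along the given path. Thus $\Phi$ extends to a local biholomorphism $U\times V\to M$. By Lemma 1.2, each $\Phi(\cdot,b)$ and each $\Phi(a,\cdot)$ is the universal covering of a leaf.

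Suppose $\Phi(a,b)$ lies in a product chart $W=W_1\times W_2$, where the $W_i$ are balls. The two plaques through this point lift to $W_1'\ni a$ and $W_2'\ni b$. By the identity theorem, $\Phi$ maps $W'_1\times W_2'$ isomorphically onto $W$. So $\Phi$ is a covering map, and $\widetilde M=U\times V$.

In general we obtain, for each $i$, a submersion $p_i:\widetilde M\to U_i$ with kernel $\bigoplus_{j\neq i}E_j$, which maps each leaf of $E_i$ isomorphically onto $U_i$. The map $p=(p_i)$ is a local biholomorphism. Moving from a base point along the leaves of the $E_i$ in turn gives a holomorphic section of $p$. Its image is open and closed, so $p$ is an isomorphism. A deck transformation preserves each $T_{U_i}$, hence is diagonal. ∎

## 2. Examples

**(2.1)** *A balanced counterexample.* Identify $G=\mathrm{PSL}_2(\mathbf C)$ with the set of triples of distinct points of $\mathbf P^1$. Left translations then act diagonally on this open subset of $(\mathbf P^1)^3$. So for a torsion-free cocompact lattice $\Lambda$, the tangent bundle of $X=\Lambda\backslash G$ has an integrable splitting into three line bundles. But $\widetilde X=\mathrm{SL}_2(\mathbf C)$ has the homotopy type of $S^3$, so it is not a product of curves.

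This manifold is balanced, as are the manifolds of class $\mathcal C$. Maps into it extend from Hartogs figures, since $\widetilde X$ is Stein. These two properties are therefore not enough for Theorem A.

**(2.2)** *A non-integrable splitting* (from the published version of [B]). Let $X=A\times\mathbf P^1$, where $A$ is an abelian surface with a basis of vector fields $\partial_1,\partial_2$. Let $\xi_1,\xi_2$ be non-commuting vector fields on $\mathbf P^1$. Then $E=T_{\mathbf P^1}$ has the non-integrable complement $F=\langle\partial_1+\xi_1,\partial_2+\xi_2\rangle$. No product decomposition of $\widetilde X$ induces this splitting. Theorem C says that every failure of integrability is of this nature.

## 3. Split maps

From now on $X$ is a compact complex manifold of class $\mathcal C$. Let $T_X=E\oplus F$ be any splitting, with projectors $P$ onto $E$ and $Q=1-P$ onto $F$. Fix a hermitian form $\eta$ on $X$ for which $E\perp F$. Let $\Delta$ be the unit disc.

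A holomorphic map $\Phi(z,w)$ from an open subset of a product of two curves to $X$ is *split* if $\Phi_z\in E$ and $\Phi_w\in F$. This property is preserved by analytic continuation.

**Theorem B.** *Let $\alpha,\beta:\Delta\to X$ be holomorphic maps tangent to $E$ and $F$ respectively, with $\alpha(0)=\beta(0)$. There is a unique split map $\Phi:\Delta^2\to X$ with $\Phi(z,0)=\alpha(z)$ and $\Phi(0,w)=\beta(w)$. In particular the splitting is complete.*

The last assertion follows from the first. A real-analytic $E$-path or $F$-path extends holomorphically to a simply connected neighbourhood of $[0,1]$ in $\mathbf C$, with the same tangency. For piecewise analytic paths one fills in the grid cell by cell.

We begin with some preliminaries.

**Lemma 3.1.** *A split germ is determined by its restrictions to the two axes. There is $\varepsilon>0$ such that the map $\Phi$ of Theorem B exists whenever $|\alpha'|,|\beta'|\le\varepsilon$. For each $r<1$, it exists on $(r\Delta)^2$ whenever the areas of $\alpha$ and $\beta$ are less than some $\varepsilon(r)>0$.*

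*Proof.* Work in a chart from a fixed finite atlas. Differentiating $Q\Phi_z=0$ and $P\Phi_w=0$ gives
$$\Phi_{zw}=dP(\Phi_w)\,\Phi_z-dP(\Phi_z)\,\Phi_w. \tag{1}$$
This determines the Taylor series of $\Phi$ from its restrictions to the axes.

Write $H(\Phi)$ for the right-hand side of (1), and consider the operator
$$\Phi\longmapsto\alpha(z)+\beta(w)-\alpha(0)+\int_0^z\!\!\int_0^wH(\Phi).$$
Let it act on holomorphic maps on $\Delta^2$ with $\Phi(0,0)=\alpha(0)$ and first derivatives bounded by a suitable fixed multiple of $\varepsilon$. Since $H$ is quadratic in these derivatives, for small $\varepsilon$ the operator is a contraction for their sup norm. Its fixed point solves (1) with the given values on the axes.

To see that this solution is split, put $a=Q\Phi_z$ and $b=P\Phi_w$. From (1) and the identity $P\,dP=dP\,Q$ we get
$$b_z=-a_w=dP(\Phi_w)\,a+dP(\Phi_z)\,b.$$
Moreover $a(z,0)=0$ and $b(0,w)=0$. So if $a$ and $b$ vanish to order $k$ at the origin, they vanish to order $k+1$. Hence $a=b=0$.

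The last assertion follows because a disc of small area has small derivative on $r\Delta$, by the mean value inequality [M-S, Lemma 4.3.1]. ∎

**(3.2)** Let $\Phi:\Omega\to X$ be a holomorphic map from a connected surface. The Zariski closure $X_0$ of its image is irreducible and of class $\mathcal C$ ([F], [V]). By [D-P, Thm. 3.4], applied to a resolution, there is a composition of blow-ups $\pi:Y\to X_0$ with $Y$ a compact Kähler manifold. The map $\Phi$ lifts to a meromorphic map $\Omega\dashrightarrow Y$ with Zariski dense image.

The next lemma is the analogue of [O1, §3] and [O2, §2] in our setting.

**Lemma 3.3.** *Let $\Omega\subset\Omega'$ be domains in a product of two curves, where $\Omega'$ is Stein and is the envelope of holomorphy of $\Omega$. Every split map $\Omega\to X$ extends to a split map $\Omega'\to X$.*

*Proof.* By Ivashkovich's theorem [I], a meromorphic map from a domain in a Stein manifold to a compact Kähler manifold extends meromorphically to the envelope of holomorphy. In view of 3.2, our map extends meromorphically to $\Omega'$.

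Resolve a point of indeterminacy, say $(0,0)$, by blow-ups. Let $\hat\Phi$ be the resulting holomorphic map and $C$ an exceptional curve. For a local holomorphic $1$-form $\theta$ on $X$, we have $\hat\Phi^*(\theta\circ P)\wedge dz=0$. Near a general point of $C$ we can write $z=x^k$, where $k\geq1$ and $x$ is a local equation of $C$. So $\hat\Phi^*(\theta\circ P)$ is a multiple of $dx$, and it restricts to zero on $C$. The same holds for $\theta\circ Q$, using $w$. Thus $\hat\Phi$ contracts every exceptional curve, and the extension is holomorphic. ∎

We write $dd^c=i\partial\bar\partial$.

**Lemma 3.4.** *For $\Phi$ as in 3.2, there are a closed positive $(1,1)$-current $T$ on $\Omega$, a locally integrable function $u\le0$ and a constant $C_0$ such that*
$$\Phi^*\eta\ \le\ T\ \le\ C_0\,\Phi^*\eta+dd^cu .$$

*Proof.* Choose a Kähler form $\omega\ge\pi^*\eta$ on $Y$. Since $\pi$ is a composition of blow-ups, there is an effective divisor $B$ on $Y$ with $-B$ relatively ample. So $\mathcal O(B)$ has a metric whose curvature $\Theta$ satisfies $C\pi^*\eta-\Theta>0$ for large $C$. Normalize it so that the canonical section has $|s_B|\le 1$. Then $dd^c\log|s_B|^2\ge-\Theta$, and therefore
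$$\omega\le C_0\,\pi^*\eta+C_1\,dd^c\log|s_B|^2$$
for some $C_0,C_1>0$.

Let $\sigma:\hat\Omega\to\Omega$ be a smooth modification on which the lift $\Psi$ of $\Phi$ to $Y$ is holomorphic. The image of $\Psi$ is not contained in $B$. Take $T=\sigma_*\Psi^*\omega$ and $u=C_1\,\sigma_*\Psi^*\log|s_B|^2$. ∎

## 4. Proof of Theorem B

Let $\omega_0=i\,dz\wedge d\bar z+i\,dw\wedge d\bar w$ and $dV=\omega_0^2/2$. For a split map put $e=|\Phi_z|^2+|\Phi_w|^2$, so that $\Phi^*\eta\wedge\omega_0=e\,dV$.

**Proposition 4.1.** *Let $\Phi$ be a split map on a domain $\Omega\subset\mathbf C^2$. Fix a compact set $K\subset\Omega$, a function $\chi\ge0$ in $C_c^\infty(\mathbf C^2)$ and a number $A\ge1$. There is a constant $C$ such that*
$$\int_{\rho<0}\chi\,e\,dV\le C$$
*for every smooth real function $\rho$, defined near $\operatorname{supp}\chi$, which satisfies:*

(i) $\{\rho\le0\}\cap\operatorname{supp}\chi\subset\Omega$ *and* $\{\rho\le0\}\cap\operatorname{supp}d\chi\subset K$;

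(ii) *on* $\operatorname{supp}\chi$ *we have* $|\rho|\le A$, $\ A^{-1}\le|\rho_z|,|\rho_w|\le A$ *and* $dd^c\rho\le A\omega_0$.

*Proof.* Take $T,u,C_0$ from Lemma 3.4, and put $\lambda=A^3\max(1,2C_0)$. Let $\tau:\mathbf R\to[0,1]$ be smooth, non-decreasing, and zero on $(-\infty,0]$. Define $f$ by $f''(x)=\exp(\lambda x)\,\tau(x)$ and $f=0$ on $(-\infty,0]$. Then
$$0\le\lambda f'\le f'',\qquad \lambda f''\le f''',$$
and $f,f',f''$ are bounded on $[0,A]$ independently of $\tau$. Below, these functions are evaluated at $-\rho$.

Terms containing a derivative of $\chi$ are supported in $K$, and involve only $f,f',f''$ and the first derivatives of $\rho$. They are bounded in terms of the masses of $T$ and $u$ on $K$. We write them $O(1)$; the bound is independent of $\rho$ and $\tau$.

Since $T$ is closed and $\chi f$ has compact support in $\Omega$, we have $\int T\wedge dd^c(\chi f)=0$. That is,
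$$\int\chi f''\,T\wedge i\partial\rho\wedge\bar\partial\rho=\int\chi f'\,T\wedge dd^c\rho+O(1).$$
Because $\Phi_z\perp\Phi_w$,
$$T\wedge i\partial\rho\wedge\bar\partial\rho\ \ge\ \Phi^*\eta\wedge i\partial\rho\wedge\bar\partial\rho\ =\ |\rho_w\Phi_z-\rho_z\Phi_w|^2\,dV\ \ge\ A^{-2}e\,dV.$$
Hence
$$\int\chi f''e\,dV\le A^3\int\chi f'\,T\wedge\omega_0+O(1).\tag{2}$$

On the other hand,
$$dd^c\bigl(f'(-\rho)\bigr)\wedge\omega_0\ \ge\ (2A^{-2}f'''-2Af'')\,dV\ \ge\ 0.$$
Since $u\le0$, the upper bound for $T$ gives
$$\int\chi f'\,T\wedge\omega_0\le C_0\int\chi f'e\,dV+\int u\,dd^c(\chi f')\wedge\omega_0\le\frac{C_0}\lambda\int\chi f''e\,dV+O(1).\tag{3}$$
As $A^3C_0/\lambda\le\frac12$, inequalities (2) and (3) give $\int\chi f''e\,dV=O(1)$. Now let $\tau$ increase to the characteristic function of $(0,\infty)$. ∎

**(4.2)** *The Hartogs radius.* Let $\alpha,\beta$ be as in the theorem. After rescaling the variables, Lemma 3.1 gives a split germ $\Phi$ at the origin. This germ continues along $\Delta\times\{0\}$. Indeed, at each step the lemma applies on a bidisc whose radius in $z$ depends only on $\alpha$ and is locally bounded below, provided we shrink the radius in $w$. Similarly it continues along $\{0\}\times\Delta$.

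For $z\in\Delta$, let $R(z)\in(0,1]$ be the supremum of the $r\le1$ such that the germ at $(z,0)$ extends to $W\times r\Delta$ for some neighbourhood $W$ of $z$. The function $v=-\log R\geq 0$ is upper semicontinuous, $v(0)=0$, and $\Phi$ is defined on
$$\Omega=\{|w|<R(z)\}.$$
We must show that $v=0$. We shall use two facts.

First, *$v$ is subharmonic*. Suppose $v<\operatorname{Re}h$ on the boundary of a disc $D\Subset\Delta$, where $h$ is a polynomial. In the coordinates $(z,w\exp h(z))$, the domain $\Omega$ contains a neighbourhood of $(\partial D\times\overline\Delta)\cup(\overline D\times\{0\})$. By Lemma 3.3, $\Phi$ extends to $D\times\Delta$ in these coordinates. Since $\operatorname{Re}h>0$ on $D$, this gives $v\le\operatorname{Re}h$ on $D$.

Second, if $v(z)>0$ there is a *singular point* $(z,w)$ with $|w|=R(z)$. By this we mean that $\Phi$ has no analytic continuation to $(z,w)$ along the segment from $(z,0)$. Otherwise the continuations would glue to a map on a neighbourhood of the closed disc $\{z\}\times\{|w|\le R(z)\}$, contrary to the definition of $R(z)$.

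**(4.3)** *A point of non-zero slope.* Suppose $v(z_*)>0$. Choose $0<r_1<|z_*|<r_2<1$ with $v<v(z_*)/2$ on $|z|=r_1$. Take a smooth function $g$ on $[r_1,r_2]$ with
$$g'>0,\qquad g(r_1)=v(z_*)/2,\qquad g(|z_*|)<v(z_*),\qquad g(r_2)>\max_{|z|=r_2}v.$$
Then $v(z)-g(|z|)$ attains a positive maximum at an interior point of the annulus. At that point $v$ is positive, and it is touched from above by a smooth function with non-zero gradient.

Make an affine change of the variable $z$ which takes this point to $0$ and normalizes the gradient. Then $v(0)>0$, and for some $\mu>0$ and some closed disc $D$ centred at $0$,
$$v(z)\le q(z)-|z|^2\quad\text{on }D,\qquad\text{where } q(z)=v(0)+\operatorname{Re}z+\mu|z|^2 .$$

**(4.4)** *The contact set.* Fix a small $\kappa>0$ such that $D$ contains $\{|z|\le4\kappa\}$. For $a\in\mathbf C$ with $|a|\le\kappa$, put
$$m(a)=\max_{z\in D}\bigl(v(z)-q(z)-\operatorname{Re}(az)\bigr).$$
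Thus $m(a)\ge0$ and $m(0)=0$. Let $S$ be the set of points where one of these maxima is attained. It is compact, and contained in $\{|z|\le\kappa\}$.

We claim that *$S$ has positive area*; this is the Alexandrov–Bakelman–Pucci argument. Let $v_j$ be smooth subharmonic functions decreasing to $v$ near $D$, and let $S_j$ be the corresponding sets. If $z_j\to z$, then $\limsup v_j(z_j)\le v(z)$. Since also $v_j\geq v$, every limit of points $z_j\in S_j$ lies in $S$. So for large $j$ the set $S_j$ lies in any given neighbourhood of $S$, and in particular in the interior of $D$.

The gradient of $v_j-q$ then maps $S_j$ onto a disc of radius $\kappa$. On $S_j$ the Hessian of $v_j-q$ is non-positive with trace $\ge-4\mu$, so its determinant lies in $[0,4\mu^2]$. The area formula gives $\operatorname{area}(S_j)\ge\pi\kappa^2/(4\mu^2)$. The same bound follows for $S$.

**(4.5)** *Finite energy.* Put
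$$\Gamma(z)=\min_{|a|\le\kappa}\bigl(m(a)+\operatorname{Re}(az)\bigr),\qquad\psi=q+\Gamma,\qquad\rho=\log|w|+\psi(z).$$
The function $\Gamma$ is concave and $\kappa$-Lipschitz, and $\Gamma(0)=0$. On $D$ we have $v\le\psi$, with equality on $S$. The inequality is strict for $|z|>\kappa$, because $\psi-v\ge|z|^2-\kappa|z|$.

We take $\kappa$ so small that, on $\{|z|\le4\kappa\}$, we have $0<\psi<v(0)+1$ and the function $\psi-\operatorname{Re}z$ is $\frac1{100}$-Lipschitz.

Let $\chi=\chi_1(z)\chi_2(w)$ be a product of non-negative cut-off functions. Here $\chi_1$ equals $1$ for $|z|\le2\kappa$ and is supported in $|z|\le3\kappa$, while $\chi_2$ equals $1$ for $\exp(-v(0)-2)\le|w|\le2$ and has compact support in $\mathbf C^*$. Then $K=\{\rho\le0\}\cap\operatorname{supp}d\chi$ is a compact subset of $\Omega$.

Approximate $\Gamma$ uniformly by smooth, concave, $\kappa$-Lipschitz functions $\Gamma_j>\Gamma$. The functions $\rho_j=\log|w|+q+\Gamma_j$ satisfy (i) and (ii) of Proposition 4.1 with a fixed $A$, since $dd^c\rho_j\le dd^cq$ and $\partial\rho_j/\partial z$ is close to $\frac12$. By Fatou's lemma,
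$$\int_{\rho<0}\chi\,e\,dV<\infty.\tag{4}$$

**(4.6)** *End of the proof.* Let $z_0\in S$. Since $v(z_0)=\psi(z_0)>0$, there is a singular point $(z_0,w_0)$, and $\rho$ vanishes there. For small $\delta>0$ introduce coordinates $(\zeta,\xi)$ by
$$z=z_0+\delta\zeta,\qquad w=w_0\exp(\delta\xi).$$
For $|\zeta|,|\xi|\le3$ we have $|\rho/\delta-\operatorname{Re}(\zeta+\xi)|\le|\zeta|/100$. Consider the set
$$N(z_0)=\{|\zeta+1|<1.7,\ |\xi+1|<0.1\}\ \cup\ \{|\zeta+1|<0.1,\ |\xi+1|<1.7\}.$$
On it, $-4\delta<\rho<0$ and $\chi=1$. We claim that
$$\int_{N(z_0)}e\,dV\ge c\,\delta^2,\tag{5}$$
with $c>0$ independent of $z_0$ and $\delta$.

Up to bounded factors, $\delta^{-2}\int_{N(z_0)}e\,dV$ is the energy of $\Phi$ on $N(z_0)$ computed in the coordinates $(\zeta,\xi)$. Suppose it is small. By Fubini's theorem there are $\zeta_1,\xi_1$ within $0.1$ of $-1$ such that the horizontal and vertical discs of radius $1.6$ centred at $(\zeta_1,\xi_1)$ have small area under $\Phi$. By Lemma 3.1, the germ of $\Phi$ at $(\zeta_1,\xi_1)$ extends to the bidisc $B$ of radius $1.5$ centred there. This bidisc contains the origin.

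The extension agrees with $\Phi$ on the convex set $B\cap\{\operatorname{Re}(\zeta+\xi)+|\zeta|/100<0\}$, which contains $(0,\xi)$ for all small real $\xi<0$. So $(z_0,w_0)$ is not singular. This contradiction proves (5).

Since $S$ has positive area, it contains at least $c'\delta^{-2}$ points at mutual distance $\ge6\delta$, with $c'>0$. The corresponding sets $N(z_0)$ are disjoint. Therefore
$$\int_{-4\delta<\rho<0}\chi\,e\,dV\ge cc'$$
for all small $\delta$, which contradicts (4). Hence $v=0$, and Theorems B and A are proved. ∎

## 5. Arbitrary splittings

**(5.1)** We recall some standard facts ([C], [Ko, IV.3], [G-H-S]). A compact manifold of class $\mathcal C$ is *rationally connected* if any two of its points are joined by a chain of rational curves. It then has a modification which is a rationally connected projective manifold. So it is simply connected and has no non-zero holomorphic $1$-form. Moreover its general point lies on a rational curve along which the tangent bundle is ample. Conversely, the existence of one such curve implies rational connectedness.

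The *rational quotient* of $X$ is an almost holomorphic map $f:X\dashrightarrow Z$ onto a compact Kähler manifold which is not uniruled. Its general fibres are the general members of a compact irreducible family of cycles covering $X$. In every member of this family, any two points are joined by a chain of rational curves.

Let $\mathcal R\subset T_X$ be the saturated subsheaf tangent to the fibres of $f$. Let $X'$ be the Zariski open set where it is a sub-bundle, and let $X^\circ\subset X'$ be the union of its compact, rationally connected leaves.

**Theorem C.** *Let $X$ be a compact complex manifold of class $\mathcal C$, with an arbitrary splitting $T_X=\bigoplus_{i\in I}E_i$. The set $X^\circ$ is Zariski open and dense, and the leaves of $\mathcal R$ in it are the fibres of a proper submersion $f:X^\circ\to Z^\circ$. Moreover:*

a) *The splitting descends to an integrable splitting of $T_{Z^\circ}$. The universal covering of $Z^\circ$ is a product $\prod_{i\in I}U_i$ inducing this splitting, and $\pi_1(Z^\circ)$ acts diagonally.*

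b) *Suppose $T_X=E\oplus F$, and write $T_{Z^\circ}=E_Z\oplus F_Z$. Then $X^\circ=X_1\times_{Z^\circ}X_2$, where the $X_i\to Z^\circ$ are proper submersions with rationally connected fibres. There are sub-bundles $E'\subset T_{X_2}$ and $F'\subset T_{X_1}$, lifting $E_Z$ and $F_Z$ isomorphically, whose inverse images in $T_{X^\circ}$ are $E$ and $F$.*

Conversely, any two lifts $E',F'$ as in b) define a splitting on the fibre product, whether or not they are integrable. So b) describes the splitting on $X^\circ$ completely.

**(5.2)** *Compact leaves.* Consider a regular foliation on an open subset of $X$. A compact rationally connected leaf is simply connected. By Reeb stability, it has a neighbourhood on which the foliation is given by a proper submersion. The nearby leaves are rationally connected, because a rational curve along which the tangent bundle of the leaf is ample deforms to them. So the union of the compact rationally connected leaves is open, and they are the fibres of a proper submersion onto a complex manifold. This applies in particular to $X^\circ$.

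Let $\Sigma$ be the union of the cycles of 5.1 which meet $X\setminus X'$. It is a closed analytic subset of $X$. Every cycle of the family is a limit of leaves and has the same dimension as they do, so in $X'$ it is locally a finite union of plaques. It is also connected. Hence a cycle contained in $X'$ is a compact rationally connected leaf, and a cycle which meets a compact leaf is equal to it. Thus $X^\circ=X\setminus\Sigma$. This set is non-empty since it contains the general fibre of $f$.

**(5.3)** *Descent.* By Proposition 1.3, applied on $Z^\circ$, it suffices to consider two summands $E,F$ and to prove b), together with the integrability and completeness of the induced splitting of $T_{Z^\circ}$.

A fibre $G$ of $X^\circ\to Z^\circ$ has trivial normal bundle and no non-zero $1$-form. So $P$ preserves $T_G$ and induces a constant endomorphism of the normal bundle. Thus $P$ descends to a projector on $T_{Z^\circ}$, and
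$$\mathcal R=\mathcal R_E\oplus \mathcal R_F,\qquad\text{where } \mathcal R_E=\mathcal R\cap E,\quad \mathcal R_F=\mathcal R\cap F.$$

The next lemma adapts Höring's argument for non-uniruled manifolds [H1].

**Lemma 5.4.** *The sheaves $E+\mathcal R$ and $F+\mathcal R$ are integrable. Hence so are $E_Z$ and $F_Z$.*

*Proof.* We use two theorems.

- On a compact Kähler manifold which is not uniruled, every torsion-free quotient of the cotangent bundle has pseudo-effective determinant. This is [Ou, Thm. 1.1] with [Cao-P, Cor. 5.2]. The projective case, which suffices when $X$ is Moishezon, is [B-D-P-P] with [C-P].
- On a compact Kähler manifold, if $\mathcal L$ is a pseudo-effective line bundle, the kernel in the tangent bundle of a non-zero section of $\Omega^k\otimes\mathcal L^{-1}$ is integrable [D].

The bundle $E_Z$ extends to a saturated subsheaf of $T_Z$, by Remmert's theorem applied to the meromorphic map $x\mapsto df(E_x)$ into the Grassmann bundle of $T_Z$. By the first theorem, $\det E_Z^*$ is pseudo-effective.

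By flattening, we may choose the model $Z$ so that no divisor of $X$ is mapped into a subset of codimension $\ge2$. Outside a subset of codimension $2$ in $X$, the map $f$ is then holomorphic and takes its values where $E_Z$ is a sub-bundle. There $df$ induces a generic isomorphism $E/\mathcal R_E\to f^*E_Z$. So $\mathcal L=\det(E/\mathcal R_E)^*$ differs from $f^*\det E_Z^*$ by an effective divisor, and is pseudo-effective.

The quotient map $T_X\to E/\mathcal R_E$ defines a section of $\Omega_X^k\otimes\mathcal L^{-1}$, where $k=\operatorname{rk}E_Z$, whose kernel is generically $F+\mathcal R$. Apply the second theorem on a Kähler modification of $X$. The case of $E+\mathcal R$ is symmetric. ∎

The following argument is that of [O2], where $X$ is projective and rationally connected.

**Lemma 5.5.** *We have $[\mathcal R_E,E]\subset E$. In particular $\mathcal R_E=\mathcal R\cap E$ is integrable. The same holds for $F$.*

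*Proof.* Let $x$ be a general point of a fibre $G$. Choose $c:\mathbf P^1\to G$ with $c(0)=x$ and $c^*T_G$ ample. Then $c^*\mathcal R_E$ is ample and $c^*(E/\mathcal R_E)$ is trivial.

In the variables $s=w$, $t=z-w$, a map is split if and only if $\Phi_t=P(\Phi)\Phi_s$. By the Cauchy–Kovalevskaya theorem, there is a unique split map near the diagonal of $\mathbf P^1\times\mathbf P^1$ with $\Phi(z,z)=c(z)$. The complement of the diagonal is a Stein surface. So Hartogs' theorem and Lemma 3.3 extend $\Phi$ to all of $\mathbf P^1\times\mathbf P^1$.

The formula $D_VU=P[V,U]$, for sections $V$ of $F$ and $U$ of $E$, defines a connection on $E$ in the directions of $F$ (see [B]). Hence $\Phi^*E$ has a holomorphic connection on each line $\{z\}\times\mathbf P^1$, and is trivial there. It follows that $\Phi^*E\cong pr_1^*c^*E$, by an isomorphism which is the identity on the diagonal. Symmetrically, $\Phi^*F$ is trivial on $\ell=\mathbf P^1\times\{0\}$.

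On $\ell$, the tensor $(U,U')\mapsto Q[U,U']$ thus gives a map from the ample bundle $c^*\mathcal R_E\otimes c^*E$ to a trivial bundle. This map is zero. Evaluating at $(0,0)$ gives $Q[\mathcal R_E,E]=0$ at $x$, hence everywhere. ∎

Let $X'_E$ be the Zariski open set where $\mathcal R_E$ is a sub-bundle. Let $X_E\subset X_E'$ be the union of the compact rationally connected leaves of $\mathcal R_E$. Define $X_F'$ and $X_F$ in the same way.

**Lemma 5.6.** *An $F$-path which meets $X'_E$ (resp. $X_E$) is contained in it. If the side $h(\cdot,0)$ of a rectangle lies in a leaf of $\mathcal R_E$, then so does each path $h(\cdot,t)$.*

*Proof.* Since $F+\mathcal R$ is integrable, $D_V$ preserves $\mathcal R_E$ for every local section $V$ of $F$. Now $D_V$ lifts the flow of $V$ to the bundle $E$, and this lift preserves $\mathcal R_E$. So $V$ preserves the ideal of the reduced analytic set $X\setminus X_E'$. Along an $F$-path, local generators of this ideal therefore satisfy a linear differential system. This gives the assertion for $X_E'$.

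On $X_E'$ the sub-bundle $\mathcal R_E\oplus F$ is integrable; let $N$ be one of its leaves. A rectangle whose side $h(\cdot,0)$ lies in $N$ is swept out by $F$-paths starting in $N$, so it lies in $N$. Its paths $h(\cdot,t)$ are then tangent to $E\cap T_N=\mathcal R_E$. This proves the last assertion.

With Theorem B, it also shows that the splitting $T_N=\mathcal R_E\oplus F$ is complete. By Lemma 1.2, two leaves of $\mathcal R_E$ joined by an $F$-path have isomorphic universal coverings. If one is compact and rationally connected, so is the other. ∎

**Lemma 5.7.** *Let $g:M'\to M$ be a proper submersion which carries a splitting $E\oplus F$ of $T_{M'}$ onto a splitting $E_M\oplus F_M$ of $T_M$. If the first is complete, so is the second.*

*Proof.* Using local holomorphic sections of $E\to g^*E_M$, an $E_M$-path lifts step by step to an $E$-path with prescribed origin. By properness, finitely many steps suffice. The same holds for $F_M$-paths. Lift the two sides from a common point, complete the rectangle in $M'$, and project it to $M$. ∎

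**(5.8)** *Proof of Theorem C.* Let $G$ be a leaf of $\mathcal R$ in $X'=X'_E\cap X'_F$. Let $G_1$ and $G_2$ be the leaves of $\mathcal R_E$ and $\mathcal R_F$ through a point of $G$. We use Lemma 5.6 and its analogue with $E$ and $F$ exchanged. They show that $G_1$ and $G_2$ are contained in $G$, and that a rectangle whose sides $h(\cdot,0)$, $h(0,\cdot)$ lie in $G$ is contained in $G$.

So the integrable splitting $T_G=\mathcal R_E\oplus \mathcal R_F$ is complete, and $\widetilde G=\widetilde G_1\times\widetilde G_2$ by Proposition 1.3. Hence $G$ is compact and rationally connected if and only if $G_1$ and $G_2$ are, and in that case $G=G_1\times G_2$. In other words,
$$X^\circ=X_E\cap X_F.$$

By Lemma 5.6 again, a rectangle whose sides $h(\cdot,0)$, $h(0,\cdot)$ lie in $X^\circ$ is contained in $X^\circ$. So the splitting is complete on $X^\circ$, and then on $Z^\circ$ by Lemma 5.7. Together with Lemma 5.4 this proves a).

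For b), let $X_1$ and $X_2$ be the leaf spaces of $\mathcal R_F$ and $\mathcal R_E$ on $X^\circ$, as in 5.2. The decompositions $G=G_1\times G_2$ show that $X^\circ\to X_1\times_{Z^\circ}X_2$ is an isomorphism. Since $[\mathcal R_E,E]\subset E$, the bundle $E$ is the inverse image of a sub-bundle $E'\subset T_{X_2}$. It lifts $E_Z$ isomorphically because $E\cap \mathcal R=\mathcal R_E$. The case of $F$ is symmetric. ∎

For Kähler manifolds, the three cases below go back to [H1], [O2] and [B-P-T], in the first two cases under a projectivity assumption.

**Corollary 5.9.** *Let $X$ be of class $\mathcal C$, with an arbitrary splitting $T_X=\bigoplus E_i$.*

a) *If $X$ is not uniruled, the splitting comes from a product decomposition of $\widetilde X$.*

b) *If $X$ is rationally connected, it comes from a product decomposition of $X$.*

c) *If all the $E_i$ are line bundles, then $\widetilde X\cong(\mathbf P^1)^r\times\mathbf C^s\times\Delta^t$.*

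*Proof.* In case a) we have $X=X^\circ=Z^\circ$. In case b) we have $\mathcal R=T_X$, so the splitting is integrable by Lemma 5.5, and Theorem A applies.

In case c), $\mathcal R$ is a sum of some of the $E_i$. So $X'=X$, and $X^\circ=X$ by 5.2. The fibres of $f$ are isomorphic to $(\mathbf P^1)^r$ by b), so $f$ is a fibre bundle. Since $Z^\circ$ is not uniruled, its universal covering is $\mathbf C^s\times\Delta^t$. Over this contractible Stein manifold the bundle is trivial, by the Oka–Grauert principle. ∎

## 6. The case of one integrable summand

**Theorem D.** *Let $X$ be a compact complex manifold of class $\mathcal C$, with $T_X=E\oplus F$ and $E$ integrable. There is a locally trivial holomorphic fibration $p:\widetilde X\to V$, with simply connected base and fibre, whose relative tangent bundle is $E$. The connection $F$ on this fibration is complete: every path in $V$ lifts to an $F$-path with any prescribed origin.*

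*Proof.* **(6.1)** The open set $X_E$ contains $X^\circ$. So it is dense, and it meets every connected open subset of $X$ in a connected set. By Theorem B and Lemma 5.6, the splitting is complete on $X_E$.

Let $g:X_E\to M$ be the proper submersion onto the leaf space of $\mathcal R_E$ (5.2). The foliations $E$ and $\mathcal R_E\oplus F$ descend to an integrable splitting of $T_M$, which is complete by Lemma 5.7. Hence $\widetilde M=U\times V$, with $E$ corresponding to $T_U$.

Call a germ of map $X_E\to V$ *distinguished* if it has the form $\gamma\circ pr_V\circ\sigma\circ g$, where $\sigma$ is a local section of $\widetilde M\to M$ and $\gamma\in\operatorname{Aut}V$. Such germs are submersions with kernel $E$, and they remain distinguished under analytic continuation in $X_E$. Two of them at the same point differ by an automorphism of $V$, because $\pi_1(M)$ acts diagonally.

**(6.2)** Every plaque of $E$ meets $X_E$. Indeed, the $F$-paths starting from a plaque cover a non-empty open set, which by Lemma 5.6 would otherwise be disjoint from $X_E$.

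Given $x\in X$, take a foliated chart $W=W_1\times W_2$ around $x$, and a distinguished germ at a point of $X_E$ on the plaque of $x$. This germ depends only on the transverse variable. So after shrinking $W_2$ it extends to a submersion $W\to V$, which is distinguished on the connected set $W\cap X_E$.

By the identity theorem, any two such submersions differ locally by an automorphism of $V$. One of them therefore continues along all paths in $X$. It defines a submersion $p:\widetilde X\to V$ with kernel $E$.

**(6.3)** Let $x\in\widetilde X$ lie over a point $\bar x\in X_E$. Choose a slice $\{u\}\times V\subset\widetilde M$ passing over $g(\bar x)$, and let $N\to V$ be the pull-back of $g$ to this slice. It is a proper submersion with simply connected fibres, so $N$ is simply connected. The map $N\to X$ thus lifts to a map $j:N\to\widetilde X$ passing through $x$. By the identity theorem, $p\circ j$ is the projection $N\to V$ followed by an automorphism of $V$.

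The bundle $F$ defines a connection on the proper map $N\to V$. Hence every path in $V$ starting at $p(x)$ lifts to an $F$-path starting at $x$.

Now let $y\in\widetilde X$ be arbitrary. By 6.2, it is joined by an $E$-path to a point $x$ as above. Given a path starting at $p(y)=p(x)$, lift it from $x$ and complete the rectangle by Theorem B. The opposite side is a lift starting at $y$. So the connection $F$ is complete. Lifting the radii of a coordinate ball in $V$ then gives a holomorphic trivialization of $p$ over that ball.

The fibre of $p$ is connected because $V$ is simply connected. The map $\pi_2(N)\to\pi_2(V)$ is surjective, hence so is $\pi_2(\widetilde X)\to\pi_2(V)$. By the homotopy exact sequence, the fibre is simply connected. ∎

*Remark 6.4.* If $E$ is not integrable, then $\mathcal R_F\neq0$ by Lemma 5.4, and $\operatorname{rk}(E/\mathcal R_E)\ge2$ by Lemma 5.5. So in dimension at most $5$ one of the two summands is always integrable, and Theorem D applies to every splitting. In dimension $6$ both can fail to be integrable: take the product of two copies of 2.2, with the roles of the summands exchanged in the second copy. When neither summand is integrable, our results describe the splitting on $X^\circ$; they do not say whether $\widetilde X$ is abstractly a product.
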